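\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\Diff}{\operatorname{Diff}^1_{\leb}(M)}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\ca}{\mathcal A}
\newcommand{\cw}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\vare}{\varepsilon}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[Fat horseshoes for conservative diffeomorphisms]{On the density of fat horseshoes\\ for conservative diffeomorphisms}
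\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every volume-preserving $C^1$ diffeomorphism of a closed manifold of dimension at least two is a $C^1$ limit of volume-preserving diffeomorphisms having a horseshoe of positive Lebesgue measure. Consequently, stable ergodicity never occurs in the space of volume-preserving $C^1$ diffeomorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$ and $\leb$ is its normalized volume. A diffeomorphism is \emph{conservative} if it preserves $\leb$. We write $\Diff$ for the space of conservative $C^1$ diffeomorphisms with the $C^1$ topology.

An invariant splitting $T_\Lambda M=E^u\oplus E^s$ over a compact invariant set is \emph{dominated} if some iterate of $Df$ stretches each unit vector of $E^u_x$ at least twice as much as each unit vector of $E^s_x$. The set $\Lambda$ is \emph{hyperbolic} if, moreover, $E^u$ is uniformly expanded and $E^s$ is uniformly contracted. A \emph{horseshoe} is a transitive, locally maximal hyperbolic Cantor set. It is \emph{fat} if it has positive Lebesgue measure.

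Diffeomorphisms of class $C^{1+\alpha}$ have no fat horseshoes. This goes back to Bowen \cite{B}, and Alves and Pinheiro \cite{AP} extended it to partially hyperbolic sets. Bowen \cite{Bo} also built a fat horseshoe for a $C^1$ surface diffeomorphism, and Robinson and Young \cite{RY} placed one inside an Anosov diffeomorphism. Those constructions do not preserve volume. We show that fat horseshoes appear next to every conservative system.

\begin{maintheorem}\label{t.A}
The diffeomorphisms having a fat horseshoe are dense in $\Diff$.
\end{maintheorem}

Call $f$ \emph{stably ergodic in class $C^1$} if all the maps in some neighborhood of $f$ in $\Diff$ are ergodic. In the usual notion of stable ergodicity only perturbations of class $C^{1+\alpha}$ are allowed. That notion holds for Anosov diffeomorphisms \cite{An} and for a $C^1$ dense set of partially hyperbolic ones \cite{ACW2}. Avila, Crovisier and Wilkinson \cite{ACW2} ask whether stable ergodicity can happen in class $C^1$. A fat horseshoe is an invariant set of intermediate measure, so Theorem~\ref{t.A} gives the answer on every manifold.

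\begin{maincorollary}\label{c.B}
Non-ergodic diffeomorphisms are dense in $\Diff$. No diffeomorphism is stably ergodic in class $C^1$.
\end{maincorollary}

In contrast, a generic element of $\Diff$ with positive entropy is ergodic \cite{ACW1}. Anosov diffeomorphisms form an open set, and we obtain the following statement about the particular case singled out in \cite{ACW2}.

\begin{maincorollary}\label{c.C}
In any dimension, every conservative Anosov diffeomorphism is a $C^1$ limit of non-ergodic conservative Anosov diffeomorphisms.
\end{maincorollary}

The closest earlier result is due to Quas \cite{Q}, who found a $C^1$ expanding circle map for which Lebesgue measure is invariant and not ergodic. It rests on the idea of Bramson and Kalikow \cite{BK} of carrying information by the majority of many slightly biased symbols, and we use that idea too. See also Kosloff \cite{K} for $C^1$ Anosov diffeomorphisms with no absolutely continuous invariant measure.

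Here is the mechanism of the proof. Volume enters a neighborhood of a horseshoe at the same rate as it leaves. By a perturbation made halfway along the orbits, we arrange that almost all the volume leaving now is volume which entered a definite time ago. Orbits which have stayed longer are then much less likely to leave. Repeating this on longer and longer time scales, we trap a set of positive measure. Sections~\ref{s.baker} to~\ref{s.fat} carry this out for baker maps with narrow gaps. Theorem~\ref{t.A} follows from a quantitative result, stated at the start of Section~\ref{s.any}, where such baker maps are extracted from the affine horseshoes of \cite{ACW2}.

\section{Baker maps and bounded distortion}\label{s.baker}

Write the points of $Q=[0,1]^u\times[0,1]^{d-u}$ as $(X,Y)$, with $X=(x,x')$, $Y=(y,y')$ and $x,y\in\RR$. We call $x,y$ the \emph{strong} coordinates and $\xi=(x',y')$ the \emph{weak} ones.

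A \emph{baker map} $B$ is given by a finite alphabet $\ca$, disjoint closed boxes $U_a\subset(0,1)^u$ and disjoint closed boxes $V_a\subset(0,1)^{d-u}$. It sends $U_a\times[0,1]^{d-u}$ affinely onto $[0,1]^u\times V_a$, with a positive diagonal linear part of determinant one which does not depend on $a$. Its maximal invariant set is a horseshoe. We write $B^\omega$ for the baker map obtained by translating the boxes along the weak coordinates by small vectors $\omega=(\omega_a)$.

A \emph{tiling} is defined in the same way, except that the $U_a$ are the cells of a regular $n_1\times\dots\times n_u$ grid of the unit cube and the $V_a$ those of a regular $n_1'\times\dots\times n'_{d-u}$ grid, all these numbers being at least $4$. It is \emph{dominated} if $n_1>n_i$ and $n_1'>n_i'$ for $i>1$. A family of baker maps $B_\gamma$, converging to a tiling as $\gamma\to0$, is \emph{narrowing} if:
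\begin{itemize}
\item the domain of $B_\gamma$ has volume $1-\gamma$;
\item the weak sides of its boxes are those of the tiling, shrunk concentrically by a common factor $1-O(\gamma^3)$;
\item its boxes are at distance at least $\gamma^4$ from each other and from the boundary.
\end{itemize}

\begin{Theorem}\label{t.baker}
Let $B_\gamma$ be a narrowing family with dominated limit, and let $A>1$, $\vare>0$. For every small $\gamma$ there are $\omega$ and a conservative $C^1$ diffeomorphism $\psi$ of $Q$, preserving $\xi$, such that $B_\gamma^\omega\circ\psi$ has a fat horseshoe. Moreover, $\psi$ is supported within distance $e^{-A/\gamma}$ of the horseshoe of $B_\gamma$, and
\[
\|\psi-\id\|_{C^1}\le\vare,\qquad |\omega|+\|\psi-\id\|_{C^0}+\|\partial_\xi(\psi-\id)\|_{C^0}\le e^{-A/\gamma}.
\]
\end{Theorem}

Until the end of Section~\ref{s.fat}, constants $c,C,C_i$ depend only on the family. We say that $g=B_\gamma^\omega\circ\psi$ is \emph{admissible} if $|\omega|\le\gamma^5$ and $\psi$ is smooth, conservative, preserves $\xi$, is supported within $\gamma^5$ of the horseshoe of $B_\gamma$, and is $\vare_0$-close to the identity in $C^1$. Here $\vare_0$ is a small constant. We say that $g$ has \emph{complexity} $k$ if $\|\psi\|_{C^2}\le e^k$, and we always take $k$ large.

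Extend $g$ arbitrarily to a measure-preserving bijection of $Q$. A point then has an itinerary $(a_t)$, with $a_t=*$ when the $t$-th iterate is outside the domain, and weak coordinates $(\xi_t)$. We denote by $\mu_g$ the stationary law of $(a_t,\xi_t)$. An event \emph{lives on} an interval $I$ if it is determined by these data for $t\in I$. It is \emph{simple} if, for some $t_0\in I$, it implies $a_{t_0}\ne *$ and is determined by the maximal $*$-free \emph{stretch} of $I$ containing $t_0$ and by the data on that stretch.

\emph{Words} never contain $*$. Along a word the weak coordinates evolve affinely. In particular $y'_{t+1}=Dy'_t+c_{a_t}$, where $D$ is diagonal and $\|D\|\le1/4$. Fixing $\xi$ in the cylinder of a word we get a \emph{slice}, which is a curvilinear rectangle in a strong plane.

By the cone conditions, the orbits following a word $w$ of length $n$ are parametrized by the initial $Y$ and the final $X$, which range over unit cubes. Let $J_w(Y,X)=|\det\partial X_0/\partial X_n|$ be the density of volume in these coordinates.

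\begin{Lemma}[Bounded distortion]\label{l.dist}
Let $g$ be admissible of complexity $k$.
\begin{enumerate}
\item $\log J_w$ has oscillation at most $Ck$. It is $e^{Ck}$-Lipschitz in $(Y,X)$ and $ne^{Ck}$-Lipschitz in $\omega$.
\item Given a word $v$ with $|v|\ge C_0k$, the word preceding it is independent of the word following it and of the final $X$, up to a factor $1\pm e^{-c|v|}$.
\item Adding $j$ letters at the left of a word multiplies $J_w$ by at most $e^{Ck-cj}(\det D)^j$, and the area of a slice by at most $e^{Ck-cj}$. The symmetric statement holds at the right.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $\log J_w$ is a sum along the orbit. Its terms are $C\vare_0$-close to $-\log\#\ca$, are $Ce^k$-Lipschitz in the point, and are $C$-Lipschitz in the tangent space to the image of $\{Y_0=\mathrm{const}\}$. A change of size $\eta\le1$ in the data $j$ steps away moves the point by at most $C\eta e^{-cj}$, and the tangent space by at most $C\eta e^{k-cj}$. A change of $\omega$ is such a change at every step. Summing these bounds gives (1) and (2). Item (3) follows from (1), since $\det D$ is close to $n_1'/\#\ca$.
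\end{proof}

We refer to (2) as the \emph{Markov property}. Our perturbations will act inside slices, so we need events to be distributed independently of $\xi$. The next lemma obtains this from tiny random translations, by a transversality argument of the kind used in \cite{F}. Norms of measures are total variation norms.

\begin{Lemma}\label{l.noise}
Let $g$ have complexity $k$ and let $C_1k<n\le k^2$. Translate the boxes by a random $\omega$, whose coordinates are independent with a fixed smooth density rescaled to size $\rho=e^{-Ck}$. Let $\lambda$ be a sum of two measures, each obtained by multiplying the resulting law by a function of the word on $[0,n]$ or on $[1,n]$, bounded by $1$ and vanishing if there is a $*$. Then, with probability greater than $1/2$,
\[
\|\lambda\|_{\text{\rm events living on }[C_1k,n]}\le\|\lambda\|_{\text{\rm letters on }[k,n]\text{\rm\ and }x'_n}+e^{-k}.
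\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{l.dist}(1), the densities $J_w$ may be replaced by their values at $\omega=0$. Take multiples $k\ll t_1\ll t_0=C_1k$ of $k$. Consider one of the two summands, and condition on the word on $[t_0,n]$ and on the final $X$. The density of $y'_{t_0}$ is
\[
F=\sum_vf_v(\cdot-S_v),\qquad S_v=\sum_{t<t_0}D^{t_0-1-t}\omega_{v_t},
\]
where $v$ is the word preceding $t_0$ and $f_v$ does not depend on $\omega$. If $p_v$ is the conditional probability of $v$, then $\|f_v\|_1\le p_v$ and $\|f_v\|_\infty\le e^{Ck}p_v(\det D)^{-t_0}$. Let $\phi$ be a smooth probability kernel rescaled by the matrix $D^{t_0-2k}$. We expand $\EE\|F-\phi*F\|_2^2$ as a sum over pairs $v,v'$.

Suppose that $v$ and $v'$ last differ at time $t\ge t_1$. The coefficient of $\omega_{v_t}$ in $S_v-S_{v'}$ is at least $\frac12D^{t_0-1-t}$. Hence the characteristic function of $S_v-S_{v'}$ at frequency $\eta$ decays rapidly in $\rho|D^{t_0-t}\eta|$. Also $|1-\hat\phi(\eta)|\le C|D^{t_0-2k}\eta|$. By Plancherel's theorem the pair contributes at most
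\[
p_vp_{v'}\,\rho^{-C}(\det D)^{t-t_0}\,4^{2k-t}.
\]
By Lemma~\ref{l.dist}(3), these contributions add up to at most $e^{Ck}\rho^{-C}4^{-t_1}$.

Group the other pairs by their common part on $[t_1,t_0)$, and use $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ in each group. They contribute at most $e^{Ck-c(t_0-t_1)}(\det D)^{-t_1}$. Choosing $t_1$ and then $t_0$, we get $\EE\|F-\phi*F\|_1\le e^{-2k}$.

After convolution with $\phi$, the term $D^{t_0-k}y'_k$ may be dropped from $y'_{t_0}$ at a cost $C4^{-k}$. What remains of $y'_{t_0}$ is a function of the letters on $[k,t_0)$.
\end{proof}

We also need a way to cut time into blocks. Let $\ell,q,L$ be large integers and $H=q\ell$. An interval between consecutive marked times is a \emph{proper gap} if its length lies in $[H,H+\ell]$.

\begin{Lemma}\label{l.mark}
Take a probability on words of length $n\ge\ell$. There is a translation-invariant rule for marking times, looking only at letters within distance $4LqH$, with the following property. Apart from the words with a repeated subword of length $\ell$, and from a set of probability $(n/\ell)e^{-cL}$, every time at distance more than $5LqH$ from the ends lies in a proper gap.
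\end{Lemma}

\begin{proof}
Order the words of length $\ell$ at random. Call $t$ a peak if the word starting at $t$ is larger than all the others starting within distance $H'=(q+1)H$. When consecutive peaks are at most $LH'$ apart, divide the interval between them into proper gaps by a fixed rule. This is possible because they are more than $H'$ apart. If no subword is repeated, three consecutive blocks of length $H'$ have their maximum in the middle block with probability $1/3$, and that maximum is a peak. Disjoint triples are independent. So the estimate holds on average, and hence for some order.
\end{proof}

\section{Correlating two sets in the plane}\label{s.plane}

We now send a union of horizontal strips onto a union of vertical strips of the same area, using an isotopy which is slow for a hyperbolically varying metric. Let $m$ be large and put
\[
\zeta=(\log m)^{-10},\qquad P=\lceil\exp m^{9/10}\rceil .
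\]
Given $0\le p\le1/4$ and $T\subset[0,1]$, let $\disc T=\sum_J\big||T\cap J|-p|J|\big|$, where $J$ runs over the intervals of the grid of mesh $1/P$.

\begin{Proposition}\label{p.plane}
Let $r,r'\in[e^{-m},P^{-2}]$. Let $T$ and $S$ be unions of at most $\zeta/r$ and $\zeta/r'$ intervals. There is a $\sqrt P$-Lipschitz function $V\colon\RR\to[0,1]$, with $\{V\le1/3\}$ of measure $1-p+O(\zeta)$ in each unit interval, for which the following holds. For every $\theta\in\RR$ there is a Hamiltonian isotopy from the identity, compactly supported in $(0,1)^2$ and running over $\log r\le t\le-\log r'$, such that:
\begin{enumerate}
\item its vector field at time $t$ has $C^2$ norm at most $e^{Cm}$, and Lipschitz constant at most $m^{-1/50}$ in the coordinates $(x,e^{-t}y)$;
\item outside a set of area $C(\zeta+\disc T+\disc S)$, the final map $(x_0,y_0)\mapsto(x_2,y_2)$ satisfies
\[
y_0\in T\iff x_2\in S;
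\]
\item outside the same set, if $y_0\notin T$, then $V(x_2+y_0+\theta)\le0.3$, and the derivative sends each vector $(1,\sigma)$ with $|\sigma|\le r/\sqrt P$ to a vector whose first component is at least $(1-p)^2(1-\zeta)$.
\end{enumerate}
\end{Proposition}

The proof takes the rest of this section. For $p<\zeta$ take the identity and $V=0$, so assume $p\ge\zeta$. Put
\[
R=\lfloor m^{1/10}\rfloor,\qquad\delta=R^{-1/2},\qquad k_j=e^{js}\quad(0\le j\le R),
\]
where the integer $s\in[m^{3/4},2m^{3/4}]$ is chosen below. We write $K$ for a fixed power of $1/\zeta$ whose exponent may change from line to line. Note that $K^R\ll e^{s/100}$ and $k_R\ll P^{1/10}$.

\subsection{A slowly revealed event}
Fix a smooth odd $1$-periodic function $\mathsf c$ with values in $[-1,1]$, equal to $\pm1$ outside a proportion $\zeta^3$ of the circle, with derivatives of bounded order at most $K$. Let $R'=R+\lceil\zeta^3R\rceil$. Choose a threshold which a sum of $R'$ fair signs exceeds with probability $p+O(\delta)$. Changing $p$ by $O(\delta)$, we assume that this probability is $p$. Let $V_j(x)$ be the probability of exceeding the threshold when the signs are independent, the $i$-th having mean $\mathsf c(k_ix)$ for $i\le j$ and mean zero for $i>j$. Put $V=V_R$. Then $V_0=p$ and
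\[
V_j-V_{j-1}=A_j(x)\,\mathsf c(k_jx),\qquad|A_j|\le K\delta,\qquad|A_j^{(i)}|\le(KRk_{j-1})^i .
\]
Integrating by parts, $V$ has mean $p+O(e^{-s/2})$ on unit intervals. The same argument applies to any threshold, so for uniform $x$ the sum of the signs is within $\zeta\sqrt R$ of our threshold with probability $O(\zeta)$. Two copies of the sum which are independent given $x$ differ by $O(\zeta^3R)$ in mean square. They are thus on opposite sides of the threshold with probability $O(\zeta)$, that is,
\begin{equation}\label{e.ind}
\int V(1-V)=O(\zeta)\quad\text{on unit intervals.}
\end{equation}
This gives the stated properties of $V$.

Suppose that $\alpha$ and $\alpha+\beta$ lie in $[1/K,K]$. We claim that
\begin{equation}\label{e.stake}
\Big|\log\frac{\alpha+\beta V_j}{\alpha+\beta V_{j-1}}\Big|\le\delta_j:=C\sqrt{\frac{\log(1/\zeta)}{R'-j}},\qquad\text{so that}\quad\sum_j\delta_j^2\le C\log^2\zeta .
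\end{equation}
Indeed, the denominator is $\EE Z$, where $Z\in[1/K,K]$ is symmetric in the $n=R'-j+1$ fair signs. If $\Sigma$ is their sum, the numerator is $\EE Z+\mathsf c(k_jx)\,\EE(Z\Sigma)/n$. Jensen's inequality and $\EE e^{t\Sigma}\le e^{nt^2/2}$ give $|\EE(Z\Sigma)|\le C\sqrt{n\log K}\,\EE Z$.

We work in each strip $[0,1]\times J$ separately. Let $y_J$ be the left endpoint of $J$, and evaluate $V_j$, $A_j$ and the phases at $x+y_J+\theta$. Let $\mathsf C$ be a periodic primitive of $\mathsf c$. Let $\chi$ be a cutoff supported in $(0,1)$ and equal to $1$ on $[\zeta,1-\zeta]$. Define
\[
a_j=\frac{(1-\zeta)\chi}{p(1-p)}\sum_{i\le j}A_i\frac{\mathsf C(k_i\,\cdot)}{k_i},\qquad\text{so that}\quad a_j'=\frac{(1-\zeta)\chi\,(V_j-p)}{p(1-p)}+O(e^{-s/2}).
\]
For $F\in[0,1]$ we have
\begin{equation}\label{e.rho}
1+\frac{(F-p)(V_j-p)}{p(1-p)}=\frac{FV_j}p+\frac{(1-F)(1-V_j)}{1-p}.
\end{equation}
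Hence $1+fa_j'\in[1/K,K]$ whenever $f\in[-p,1-p]$.

\subsection{The scales of $T$}
Remove a proportion $\zeta$ from each end of $J$ to get $J'$. Add an initial segment of $J'$ to $T$, or remove one from it, so as to get a set $T'$ of density $p$ in $J'$. For $\varrho>0$, let $f^\varrho$ be $(\one_{T'}-p)\one_{J'}$ mollified by a fixed even kernel at scale $\max(\varrho,r)$, and multiplied by a cutoff in $\varrho$ which passes from $1$ to $0$ between $\zeta|J|/8$ and $\zeta|J|/4$. Let $b^\varrho$ be its primitive, compactly supported in $J$, and let $\dot b^\varrho=\varrho\,\partial_\varrho b^\varrho$. Write $f=f^r$ and $b=b^r$. Then $p+f=\one_T$ outside a subset of $[0,1]$ of measure $C(\zeta+\disc T)$.

Let $\Delta^0_n(y)$ be the supremum of $\varrho|(f^\varrho)'|+\sum_{i=0}^2\varrho^{i-1}|(\dot b^\varrho)^{(i)}|$ over $\varrho\in[e^{n-1},e^n]$ and over the points of $J$ within $K\varrho$ of $y$. Put $\Delta_n=\sum_{i\ge0}e^{-i}\Delta^0_{n-i}$, so that $\Delta_n\le K$. Between the two extreme scales, the quantities in the supremum are convolutions of a fixed bounded function with rescaled smooth kernels of mean zero. Below scale $r$ they decay geometrically. The inequality of Sobolev and the theorem of Plancherel thus give $\int\sum_n\Delta_n^2\le K$. So $\sum_n\Delta_n^2\le K$ outside a set of measure $\zeta$.

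For the remaining $y$, the average over $s$ of $\sum_n\sum_{i\ne j}\Delta^2_{n-is}\Delta^2_{n-js}$ is at most $KR^2m^{-3/4}\le KR^{-5}$. Now, if nonnegative numbers $z_j$ satisfy $\sum_{i\ne j}z_iz_j\le\eta^2$, then all but the largest of them add up to at most $\eta$. By the Cauchy--Schwarz inequality, for nine tenths of the values of $s$,
\begin{equation}\label{e.sparse}
\sup_n\sum_{j=1}^R\Delta_{n-js}(y)\le K\quad\text{outside a set of $y$ of measure $C\zeta$.}
\end{equation}
We fix an $s$ which works for both $T$ and $S$.

\subsection{An exact isotopy}
For $\log r\le t\le0$, let $f_j,b_j,\dot b_j$ be the above functions at scale $r_j=e^t/k_j$, and let $f_{R+1}=f$, $b_{R+1}=b$. Define $X_j(x,y)=(\tilde x,y)$ and $Y_j(x,y)=(x,\tilde y)$ by
\[
\tilde x+f_j(y)a_{j-1}(\tilde x)=x+f_j(y)a_j(x),\qquad
\tilde y+b_j(\tilde y)a_j'(x)=y+b_{j+1}(y)a_j'(x).
\]
These are one-dimensional rearrangements, as in \cite{Mo}. The map $Y_j$ sends the density $1+f_{j+1}a_j'$ to $\rho_j=1+f_ja_j'$, and $X_j$ sends $\rho_j$ to $\tilde\rho_j=1+f_ja_{j-1}'$. So
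\[
\Phi_t=X_1Y_1\cdots X_RY_R
\]
sends $\rho=1+f(y)a_R'(x)$ to area, for every $t$. The isotopy $\Phi_t\Phi_{\log r}^{-1}$ ends at the map $(x_0,y_0)\mapsto(x_1,y_1)$ given by
\begin{equation}\label{e.half}
x_0=x_1+f(y_0)a_R(x_1),\qquad y_1=y_0+b(y_0)a_R'(x_1).
\end{equation}
The pair $(x_1,y_0)$ has density $\rho$.

To find the Hamiltonian, note that $X_j$ pulls $(x+f_ja_{j-1})dy$ back to $(x+f_ja_j)dy$, and $Y_j$ pulls $(y+b_ja_j')dx$ back to $(y+b_{j+1}a_j')dx$. This remains true in $(x,y,t)$-space, where
\[
(x+f_ja_i)\,dy+(y+b_ja_i')\,dx=d(xy+b_ja_i)-\dot b_ja_i\,dt .
\]
It follows that the Hamiltonian is $\sum_jH_j$, with
\[
H_j=h_j\circ(P_jY_{j-1})^{-1},\qquad h_j(\tilde x,y)=\dot b_j(y)\big(a_j(x)-a_{j-1}(\tilde x)\big).
\]
Here $(\tilde x,y)=X_j(x,y)$, $P_j=X_1Y_1\cdots X_{j-1}$ and $P_1=Y_0=\id$.

From now on derivatives are taken in the coordinates $(x,e^{-t}y)$, and Hamiltonians are multiplied by $e^{-t}$ accordingly. The scale $r_j$ becomes $1/k_j$. Follow a point $(x,y)$ through the factors of $\Phi_t$, and write $\Delta_{(j)}=\Delta_{\lceil t\rceil-js}(y)$. The maps $X_i,Y_i$ move points by at most $K/k_i$. Hence the functions of index $j$ are evaluated where $\Delta_{(j)}$ controls them, and $|b_j-b_{j+1}|\le Cr_j\Delta_{(j)}$ there. The function $k_j(a_j-a_{j-1})$ has size $K\delta$, as have its derivatives in the variable $k_jx$. Implicit differentiation gives
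\begin{equation}\label{e.matrix}
DX_j=\begin{pmatrix}\sigma_j&O(K\delta\Delta_{(j)})\\0&1\end{pmatrix},\qquad
DY_j=\begin{pmatrix}1&0\\O(K\delta\Delta_{(j)})&\sigma_j'\end{pmatrix},
\end{equation}
where $\sigma_j,\sigma_j'$ are the ratios of the densities. It also gives $|D^ih_j|\le K\delta\Delta_{(j)}k_j^{i-2}$ for $i\le2$. Derivatives of order $i$ of $X_j^{\pm1}$ and $Y_{j-1}^{\pm1}$ are at most $Kk_j^{i-1}$, and those of $P_j^{\pm1}$ are at most $K^Rk_{j-1}^{i-1}$. Therefore
\begin{equation}\label{e.hess}
|D^2H_j|\le K\delta\Delta_{(j)}\big(1+\|DP_j^{-1}\|^2\big).
\end{equation}

\begin{Lemma}\label{l.good}
Outside a set of $\rho$-measure $C\zeta$, for all $t$ and $j$,
\[
\|DP_j^{-1}\|\le KR^{1/20}\qquad\text{and}\qquad\sum_i|D^2H_i|\le KR^{-2/5}.
\]
\end{Lemma}

\begin{proof}
Fix $t$ and let $\nu=\pm1000$. Let $I_j$ be the mean of $(\sigma_1\cdots\sigma_j)^\nu$. On the domain of $X_j$ this quantity is $G(\tilde x,y)\sigma_j^\nu$, where $\sigma_j=\rho_j(x,y)/\tilde\rho_j(\tilde x,y)$. Both $\log G$ and $\log\tilde\rho_j$ have $x$-derivative at most $K^Rk_{j-1}$, so replacing $\tilde x$ by $x$ changes them by $O(e^{-s/2})$. In particular,
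\[
\int G(\tilde x,y)\rho_j=I_{j-1},\qquad\int G(\tilde x,y)\sigma_j^{-1}\rho_j=I_{j-1}\big(1+O(e^{-s/2})\big).
\]
By \eqref{e.stake}, $\sigma_j^\nu\le1+\nu(1-\sigma_j^{-1})+C\delta_j^2$. Hence $I_j\le\exp(C\log^2\zeta)$, and $(\sigma_1\cdots\sigma_j)^{\pm1}\le R^{1/20}$ outside a set of measure $m^{-4}$.

By downward induction on $j$, the point $Y_jX_{j+1}\cdots Y_R(x,y)$ moves with $t$ at speed at most $K/k_j$. So $|\partial_t\log\sigma_j|\le K$. A union bound over $j$ and over a net of mesh $R^{-2}$ in $t$ gives $(\sigma_1\cdots\sigma_j)^{\pm1}\le2R^{1/20}$ for all $t,j$, outside a set of measure $1/m$.

The product of the determinants in \eqref{e.matrix} is a density, and lies in $[1/K,K]$. So the partial products of the diagonal parts, and their inverses, are at most $KR^{1/20}$. After conjugation by these products, the off-diagonal parts add up to at most $K\delta R^{1/10}\ll1$, by \eqref{e.sparse}. This proves the first bound. The second follows from \eqref{e.hess} and \eqref{e.sparse}.
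\end{proof}

\subsection{Truncation}
Using Hilbert--Schmidt norms, put
\[
q_j=R^{1/2}\Big|\sum_{i<j}D^2H_i\Big|^2+R^{-1/8}\|DP_j^{-1}\|^2,\qquad\chi_j=\prod_{i\le j}\chi_0(q_i),
\]
where $\chi_0$ decreases from $1$ to $0$ on $[1,2]$. We replace the Hamiltonian by $\sum_j\chi_jH_j$. Derivatives of order $i$ of $\chi_j$ are at most $K^Rk_{j-1}^i$. So the new Hessian is $\sum_j\chi_jD^2H_j+O(e^{-s/2})$. Where $\chi_j>0$ we have $|\sum_{i\le j}D^2H_i|\le2R^{-1/4}$, by \eqref{e.hess}. Since $\chi_j$ decreases with $j$, summation by parts bounds the Hessian by $3R^{-1/4}$ everywhere. This gives (1). The Hamiltonian is unchanged near the trajectories of Lemma~\ref{l.good}, so \eqref{e.half} still holds near them.

For $0\le t\le-\log r'$ we use the same construction for $S$, exchanging $x$ with $y$ and reversing time. Outside a set of area $C\zeta$ it gives
\begin{equation}\label{e.half2}
y_2=y_1+\hat f(x_2)\hat a_R(y_1),\qquad x_1=x_2+\hat b(x_2)\hat a_R'(y_1),
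\end{equation}
and $(y_1,x_2)$ has the corresponding density $\hat\rho$. The points $y_0,y_1$ lie in one grid interval, and so do $x_1,x_2$. Thus both halves use the value $V(x_2+y_0+\theta)$, up to $O(P^{-1/2})$. By \eqref{e.ind} and \eqref{e.rho}, outside a set of area $C(\zeta+\disc T)$ the value used by the first half is at least $3/4$ if $y_0\in T$, and at most $1/4$ if not. The same holds for the second half and $x_2\in S$. This proves (2) and the first claim of (3).

Finally, at these points $\rho,\hat\rho\le(1-p)^{-1}+O(e^{-s/2})$ when $y_0\notin T$. Also $|f'a_R|\le K/r$, and $|ba_R''|,|\hat b\hat a_R''|\le Kk_R/P$. Differentiating \eqref{e.half} and \eqref{e.half2}, the first component in (3) is $(\rho\hat\rho)^{-1}+O(KP^{-1/2})$. The proof of Proposition~\ref{p.plane} is complete.

\section{Pairing exits with entrances}\label{s.pair}

We insert this isotopy into the dynamics. Let $g$ be admissible of complexity $k$, let $m,r,r'$ be as in Section~\ref{s.plane}, and let $n\ge C_2(k+m+H)$. Let $\cw$ be a set of words with lengths in $[n,3n]$. Assume that distinct \emph{occurrences} $[a,b]$, $[a',b']$ of words of $\cw$ in one sequence always satisfy, after exchanging them if necessary,
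\begin{equation}\label{e.sep}
a'\ge a+H\qquad\text{and}\qquad b'\ge b+H.
\end{equation}
For each $w\in\cw$, placed on $[a,b]$, we are given $p_w\le1/4$ and two subsets $T_w,S_w$ of its cylinder. They are simple events determined by letters, living on $[a-H,b]$ and $[a,b+H]$ respectively. We assume that in each slice they consist of at most $\zeta/r$ horizontal and $\zeta/r'$ vertical strips.

A slice of $w$ is \emph{regular} if deleting the first $H$ letters multiplies its area by at least $P^2/r$, and deleting the last $H$ letters multiplies it by at least $P^2/r'$. The \emph{discrepancy} of $T_w$ in a slice is the infimum of
\[
\sum_i|\area(T_w\cap\Sigma_i)-p_w\area\Sigma_i|+\area(T_w\cap\Sigma_\infty)+p_w\area\Sigma_\infty .
\]
Here the $\Sigma_i$ are disjoint subslices of relative area at most $P^{-2}$, obtained by adding at most $H$ letters at the left, and $\Sigma_\infty$ is the rest of the slice. The definition for $S_w$ is symmetric. Put
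\[
\beta=\sum_{w\in\cw}\Big(\zeta\,\mu_g(w)+\int(\text{discrepancies of $T_w$ and $S_w$})\,d\xi\Big).
\]

\begin{Proposition}\label{p.pair}
There is a smooth conservative $\phi$, preserving $\xi$, such that $g'=g\circ\phi$ has complexity $Cn$ and the properties below. They refer to a set of \emph{served} slices, which contains all the regular ones except for a proportion $e^{-cn}$ of each cylinder.
\begin{enumerate}
\item $\phi$ is supported within $e^{-cn}$ of the horseshoe of $g$ and moves points by at most $e^{-cn}$. Moreover, $\|\phi-\id\|_{C^1}\le Cm^{-1/50}$ and $\|\partial_\xi(\phi-\id)\|\le Cm^{-1/50}\|\partial_\xi(\psi-\id)\|+e^{-cn}$.
\item $\mu_{g'}=\mu_g$ for events living on fewer than $n$ consecutive times.
\item The $\mu_{g'}$-probability that a served occurrence starts at time $0$ and exactly one of $T_w,S_w$ holds is at most $C\beta$.
\item Let $A$ be a simple event living on $I$. Suppose that no sequence in $A$ has, inside the stretch determining $A$, an occurrence for which both $T_w$ and $S_w$ hold. Then
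\[
\mu_{g'}(A)\le\int_A\prod\frac{1+2\zeta}{(1-p_w)^2}\,d\mu_g+C\beta|I|,
\]
the product being over the occurrences in that stretch.
\item If $g$ is a baker map and numbers $\theta_w$ are given, the factor of each served occurrence in \textup{(4)} with $[a-H,b+H]$ inside the stretch may be multiplied by the indicator of $\{V(x+y+\theta_w)\le1/3\}$. Here $(x,y)$ is the normalized position, in the slice of $w$, of the slice of the word on $[a-H,b+H]$. The function $V$ depends only on that word.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Charts.} Place $w$ on $[a,b]$, and consider the time at which its slices for the tiling are roughly squares, of side $\eta\le e^{-cn}$. This time is at distance at least $cn$ from $a$ and $b$. Fix a small $\vartheta>0$. We write $o$ for exponents which are much smaller than $\vartheta$ once $\vare_0$ and $1/C_2$ are small. The slices have sides $\eta^{1\pm o}$. By domination, $\xi$ ranges over a box with sides at least $\eta^{1-4\vartheta}$. Cut this box into cubes of side $\eta^{1-2\vartheta}$. Discard the cubes meeting the boundary of the weak range of an extension of $w$ by at most $H$ letters. They make up a proportion at most $e^{-cn}$.

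Each remaining cube defines a piece of the cylinder. Follow it during the times at which the ratio $e^t$ of width to height of its slices goes from $r/P$ to $P/r'$. We call these iterates a \emph{tower}. Its levels have diameter at most $\eta^{1-3\vartheta}$, and $t$ increases by an amount in $[c,C]$ at each step.

The sides of the piece and of its strips are iterates of hyperplanes $x=\mathrm{const}$ or $y=\mathrm{const}$. The orbits of two of its points stay $\sqrt\eta$-close for $c|\log\eta|$ steps in both directions. By contraction of cones, the tangent spaces to the sides of each of the two kinds agree up to $\eta^\alpha$, with $\alpha>0$ independent of $\vartheta$. Take $\vartheta\ll\alpha$. Then there is an affine chart of the first level, preserving $\xi$, in which the piece is $[0,1]^2\times\text{cube}$ and the sets $T_w,S_w$ are $\{y\in T\}$, $\{x\in S\}$, all up to errors $e^{-cn}$. Shrink the chart slightly so that its image is inside the piece, and transport it by $g$. It stays affine up to $e^{-cn}$ along the tower. For every $\xi$ in the cube, $\disc T$ is at most a constant times the relative discrepancy in that slice, plus $O(1/P)$. The same holds for $S$.

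Serve a cube if it contains a regular slice. At each level of its tower, let $\phi$ be the corresponding portion of the isotopy of Proposition~\ref{p.plane}. Its Hamiltonian is cut off in $\xi$, in a layer of relative width $\eta^\vartheta$ along the boundary of the cube. The cutoff adds $\eta^{\vartheta-o}$ to the derivative, and the shear of the chart in the $\xi$ direction is $O(\|\partial_\xi(\psi-\id)\|)$. This gives (1) and the complexity, provided the levels are disjoint.

\emph{Order of the towers.} Take two served occurrences as in \eqref{e.sep} on one $g$-orbit. At common times the second has narrower and taller slices than the first. So, unless the first tower ends before the second begins, the orbit is in both at some time. Compare both slices with that of the word on $[a',b]$. By regularity and Lemma~\ref{l.dist}(1), their ratios of width to height differ by a factor at least $cP^4/(rr')$. Being in both towers allows only $CP^2/(rr')$. Hence the levels are disjoint, and towers are visited in the order of the occurrences.

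\emph{Itineraries.} Consider a \emph{hybrid} dynamics, in which $\phi$ is applied for some occurrences and omitted for others. It preserves volume. Let $[a_i,b_i]$ be the successive occurrences whose towers are visited by an orbit, and let $\alpha^i$ be the $g$-itinerary of the point leaving the $i$-th tower. Since $\phi$ preserves each level, $\alpha^{i-1}$ and $\alpha^i$ agree on $[a_i,b_i]$. The $i$-th and $(i+1)$-th occurrences both appear in $\alpha^i$, so they satisfy \eqref{e.sep}. Therefore
\begin{equation}\label{e.read}
\text{the true itinerary agrees with $\alpha^i$ on $[a_i,b_{i+1}]$.}
\end{equation}
Any other served occurrence in the true itinerary would lie in some $[a_i,b_{i+1}]$, and its tower would have been visited. So there is none.

By \eqref{e.read}, $T_w$ is read at the entrance of the tower and $S_w$ at its exit. Call an entering point \emph{faulty} if it is in the exceptional set of Proposition~\ref{p.plane}, in the cutoff layer, or in the sets of relative measure $e^{-cn}$ neglected above. Faulty points have measure at most $C\beta$. This proves (3).

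Let $I=[t_1,t_2]$. Start from Lebesgue measure at time $t_1$ and go forward. By \eqref{e.read}, omitting the occurrences with $b>t_2$ does not change the data on $I$. Now start this hybrid dynamics from Lebesgue measure at time $t_2$ and go backward. Omitting the occurrences with $a<t_1$ again changes nothing. Thus $\mu_{g'}$ coincides on $I$ with the law of the hybrid dynamics which uses only the occurrences inside $I$. This proves (2).

\emph{Comparison.} Use this last dynamics, and fix the stretch and its word. The event $A$ is the same subset of the $(Y,X)$-space for $g$ and for the hybrid dynamics, so we only have to compare the two densities. Orbits meeting a faulty point during $I$ have measure at most $C\beta|I|$. For the other orbits in $A$, the hypothesis shows that $T_w$ fails in every tower.

The hybrid orbit and the $g$-orbit with the same $(Y,X)$ have the same weak coordinates. They stay $e^{-cn}$-close, and exponentially closer away from the towers. The ratio of the densities is the inverse ratio of the expansions of the $x$-component of an initially horizontal vector. At the entrance of a tower this vector has slope at most $Cr/P$ in the chart, so Proposition~\ref{p.plane}(3) applies. During the last part of the tower $\phi$ is the identity, so the two vectors leave it with slopes differing by $O(1/P)$. Hence each tower multiplies the density by at most $(1+2\zeta)(1-p_w)^{-2}$. This proves (4). Item (5) follows from the first claim of Proposition~\ref{p.plane}(3), since for a baker map the sets $T,S$ are determined by the word on $[a-H,b+H]$.
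\end{proof}

\section{A fat horseshoe near a baker map}\label{s.fat}

Given $N$, call $W_t=(a_{t-N},\dots,a_{t+N})$ the \emph{state} at time $t$. Let $G$ be a set of words of length $2N+1$. A time $t$ is \emph{good} if $W_t\in G$, and \emph{bad} otherwise. We write $G_I$ for the event that all times in $I$ are good. A \emph{run} is a maximal interval of good times.

\begin{Definition}
Let $g$ be admissible of complexity $N/C_0$ and let $\mu=\mu_g$. We call $(g,G,N,\Gamma)$ a \emph{stage} of \emph{mass} $\mathsf m=\mu(G_{[0,N]})$ if
\begin{equation}\label{e.flux}
\mu(G_{[1,N]}\setminus G_0)\le\Gamma\mathsf m/N
\end{equation}
and if, for all $w\in G$ and $E\subset G$, the inequality
\begin{equation}\label{e.doeb}
\mu\big(W_{100N}\in E,\ G_{[0,100N]}\mid W_0=w\big)\le\mu\big(W_0\in E\mid G_{[-N,0]}\big)+\tfrac1{10}
\end{equation}
holds, together with its time reversal.
\end{Definition}

By stationarity, \eqref{e.flux} bounds the frequency of both the starts and the ends of long runs. Condition \eqref{e.doeb} is of Doeblin type, and can be achieved by removing a few states. Given a set of states $G$, call $w\in G$ \emph{slow} if for some $E\subset G$ and some $10N\le t\le100N$,
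\[
\mu\big(W_t\in E,\ G_{[0,t]}\mid W_0=w\big)>\mu(W_0\in E\mid G_0)+\tfrac1{50}.
\]

\begin{Lemma}\label{l.prune}
Let $g$ have complexity $N/C_0$, and let $\eta$ be small. Suppose that the events
\[
G_0\setminus G_{[-2N,2N]}\qquad\text{and}\qquad G_{[0,40N]}\cap\{W_{20N}\text{ and }W_{40N}\text{ are slow}\}
\]
have measure at most $\eta\mu(G_0)$, and that the same holds with time reversed. Then some $G'\subset G$ gives a stage $(g,G',N,C\eta)$ of mass at least $(1-C\eta)\mu(G_0)$.
\end{Lemma}

\begin{proof}
For $0\le t\le N$, let $h_t(W_t)$ be the conditional probability that $G_{[t,40N]}$ holds and $W_{20N},W_{40N}$ are slow. Stop at the first $t$ with $h_t(W_t)>1/50$. By the Markov property, the part of $G_{[0,N]}$ where there is such a $t$ has measure at most $C\eta\mu(G_0)$. If $h_t(w)\le1/50$, stop instead at the first of the times $20N,40N$ at which the state is not slow. This shows that the left side of \eqref{e.doeb} is at most $\mu(W_0\in E\mid G_0)+1/20$.

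Let $G'$ consist of the states satisfying this last bound in both directions. Then $\mu(G_N\setminus G'_{[0,N]})\le C\eta\mu(G_0)$, which gives the mass and \eqref{e.doeb}. It also gives \eqref{e.flux}, because the $N$ events $G'_{[t+1,t+N]}\setminus G'_t$, $0\le t<N$, are disjoint subsets of $G_N\setminus G'_{[0,N]}$.
\end{proof}

In the first stage we may only use cylinders of length much greater than $1/\gamma$. Most of the volume has escaped by then, and we must work with what is left.

\begin{Proposition}\label{p.first}
Given $A,\vare,\Gamma$, for every small $\gamma$ there is a stage $(g,G,N,\Gamma)$ with $N\ge A/\gamma$, whose mass is bounded below in terms of $A$. The map $g=B_\gamma\circ\psi$ satisfies the bounds of Theorem~\ref{t.baker}.
\end{Proposition}

\begin{proof}
Let $\mu=\mu_{B_\gamma}$. It gives each word of length $j$ the measure $(1-\gamma)^j\bar\mu$, where $\bar\mu$ is the uniform probability. Here constants may depend on $A$, and $o(1)$ refers to $\gamma\to0$. Put $n_0=\lceil A'/\gamma\rceil$ with $A'\gg A$, and
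\[
q=L=\lceil\log(1/\gamma)\rceil,\quad\ell=\lfloor1/(\gamma q^5)\rfloor,\quad H=q\ell,\quad l=H-3\ell,\quad p=\gamma l\sim q^{-4}.
\]
Apply Lemma~\ref{l.mark} to $\bar\mu$. To a proper gap starting at $z$ associate the blocks $I^\pm=[z,z+l)\pm n_0$ and the word on $[z-n_0+l+\ell,\,z+n_0-\ell]$. These words form $\cw$. Let $T_w$ say that the last $*$ before $w$ is in $I^-$, and let $S_w$ say that the first $*$ after $w$ is in $I^+$.

Take $m=\lceil H\log\#\ca\rceil$, $r=(n_1')^{\ell-H}$, $r'=n_1^{\ell-H}$ and $p_w=p$. The numbers of strips are at most $C(n_1')^{H-2\ell}$ and $Cn_1^{H-2\ell}$, and all slices are regular. For $\xi$ outside a set of relative measure $O(H\gamma^3)$, each of the $H$ extensions at either end retains, in every subslice, the same fraction $1-\gamma+O(\gamma^3)$ of the area. Using subslices with $\ell$ extra letters, we get $\beta=O((\zeta+p^2)/H)=o(\gamma)$. Let $g$ be given by Proposition~\ref{p.pair}, with independent uniform $\theta_w\in[0,1]$, and let $\nu=\mu_g$. Take $N=Cn_0$ so that $g$ has complexity $N/C_0$. Let $G$ consist of all words of length $2N+1$.

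\emph{Exits.} We claim that under $\nu$, the probability that a stretch longer than $2n_0+2H$ ends at time $0$ is $o(\gamma)$. If $0$ lies in the block $I^+$ of a served occurrence, this is Proposition~\ref{p.pair}(3). The remaining event has $\mu$-measure $o(\gamma)$, since these blocks cover all but a fraction $o(1)$ of the times. Apply Proposition~\ref{p.pair}(4) to the disjoint union of $n_0$ consecutive shifts of this event. The product there is bounded, and the claim follows.

By Proposition~\ref{p.pair}(2), an interval of length $2n_0-2H$ is $*$-free with $\nu$-probability $\mathsf m+o(1)$, where $\mathsf m=e^{-2\gamma n_0}$. Also, stretches end with frequency at most $\gamma$. By the claim, the same value $\mathsf m+o(1)$ holds for all lengths from $2n_0$ to $200N$.

\emph{Independence.} Consider words on $[-N,101N]$. The number of occurrences in such a word is at most $(102N-2n_0)/H+3$. By items (4) and (5) of Proposition~\ref{p.pair}, up to a measure of mass $o(1)$,
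\[
\nu\le\mathsf m\,F\bar\mu,\qquad F=\prod\frac{\one\{V(x+y+\theta_w)\le1/3\}}{1-p}.
\]
The function $F$ is bounded. Any bounded number of its factors may be omitted, since $p\to0$. So we may assume $F=F_1F_2F_3$, where $F_1$ lives on $[-N,N]$, $F_3$ lives on $[9N,101N]$, and each occurrence in $F_2$ has at least $H$ letters in $(N,9N)$.

Each factor has mean $1+O(\zeta)$ in $\theta_w$, and there are $O(q^4)$ factors. Keep the letters outside $(N,9N)$ and draw those inside twice. With probability $1-o(1)$, the words $w$ appearing in the two copies of $F_2$ are all distinct. By the second moment, the $\bar\mu$-average of $F_2$ over the inside letters tends to $1$ in mean. In the same way, $\int F_1d\bar\mu$ and $\int F_3d\bar\mu$ tend to $1$.

Hence, for some choice of the $\theta_w$, the joint law of the words on $[-N,N]$ and $[9N,101N]$, on the event that there is no $*$, is at most $\mathsf m$ times a product probability, up to mass $o(1)$. Its total mass is $\mathsf m+o(1)$, so it is $o(1)$-close to this bound. Thus the slow states, in either direction, have measure $o(1)$. Lemma~\ref{l.prune} finishes the proof.
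\end{proof}

For the inductive step put $L=\lceil C\log(1/\Gamma)\rceil$. We write $a\lesssim b$, or $a=\tilde O(b)$, when $|a|\le CL^Cb$.

\begin{Proposition}\label{p.step}
Let $(g,G,N,\Gamma)$ be a stage of mass $\mathsf m\ge1/N$, with $\Gamma$ small and $\Gamma\ge(\log N)^{-2}$. There is a stage $(g^+,G^+,N^+,\Gamma^+)$ with $3N\le N^+\lesssim N$, $\Gamma^+\lesssim\Gamma^2$ and mass at least $\mathsf m(1-\tilde O(\Gamma))$. The map $g^+$ is obtained by a weak translation of size at most $e^{-N}$ and a bounded number of applications of Proposition~\ref{p.pair} with $m,n\ge N$. We assume that these keep the map admissible.
\end{Proposition}

\begin{proof}
All measures are divided by $\mathsf m$. We consider intervals of length at most $n\lesssim N$, where $n=300N^+$ is fixed by the choices below. Errors of order $e^{-cN}$, such as those in the Markov property, are negligible and are omitted.

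\emph{Step 1. Loss of memory.} Let $\mathsf Q(w,E)$ be the left side of \eqref{e.doeb}, and let $\pi$ be the probability on its right side. By \eqref{e.flux}, $\|\pi\mathsf Q-\pi\|\le C\Gamma$. Let $\lambda$ be any probability on $G$. Induction on \eqref{e.doeb} shows that $\lambda\mathsf Q^j$ is at most $2\pi$ plus a measure of mass $10^{-j}+Cj\Gamma$. So, from $j=L$ on, each step loses mass $\tilde O(\Gamma)$, and all but $\tilde O(\Gamma)$ of the mass is on states with $\mathsf Q(w,G)\ge0.99$. For these states $\|\mathsf Q(w,\cdot)-\pi\|\le1/4$. Hence the distance $e_j$ from $\lambda\mathsf Q^j$ to the multiple of $\pi$ with the same mass satisfies $e_{j+1}\le e_j/4+\tilde O(\Gamma)$.

Put $k=300LN$. We have shown the following, for any $A\subset G_0$ determined by the states up to time $0$:
\begin{equation}\label{e.memory}
\mu\big(A\cap G_{[0,k]}\setminus G_{[0,n]}\big)\lesssim\Gamma\mu(A),\qquad
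\big\|(\one_A-c_A)\one_{G_{[0,n]}}\mu\big\|\lesssim\Gamma\mu(A).
\end{equation}
Here $c_A=\mu(A\cap G_{[0,k]})$, and the norm refers to the letters on $[k-2N,n+N]$. By the Markov property, we may add the final $X$ to these data.

Let $\ell=3C_1k$ and $T=G_{[1,\ell]}\setminus G_0$. Put $\gamma_*=\mu(T)\lesssim\Gamma/\ell$. Apply \eqref{e.memory} to a shift of $G_{[1,N]}\setminus G_0$. Then apply Lemma~\ref{l.noise} to $((1-\gamma_*)\one_{G_{[1,n]}}-\one_{G_{[0,n]}})\mu$. After a weak translation of size at most $e^{-N}$, which changes the measures of words negligibly,
\begin{equation}\label{e.equi}
\mu(T\setminus G_{[1,n]})\lesssim\frac{\Gamma^2}\ell,\qquad
\big\|(\one_T-\gamma_*)\one_{G_{[1,n]}}\mu\big\|\lesssim\frac{\Gamma^2}\ell,
\end{equation}
where the norm refers to all events living on $[\ell,n+N]$. We choose the translation so that the time reversal of \eqref{e.equi} holds too. By stationarity it has the same $\gamma_*$. The law $\mu$ now refers to the translated map.

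\emph{Step 2. The perturbations.} Take $m=C\ell$ and $r=r'=e^{-m}$. Then take a large constant $q$, and put $H=q\ell$. Apply Lemma~\ref{l.mark} to $\mu$ on $G_{[0,n]}$. Repeated subwords are negligible by Lemma~\ref{l.dist}(3), so the rule fails on a set of measure $\tilde O(\Gamma)$.

Divide each proper gap into blocks of \emph{classes} $1,\dots,q$ and length $\ell$, followed by a block of class $0$ and length at most $\ell$. Let $n_0=100LqH$. A run longer than $3n_0/2$ which follows the bad time $t$ has \emph{initial class} $i$ if $t+n_0$ is in a block of class $i$. If $t+n_0$ is in no block, its initial class is $\infty$. The \emph{final class} is defined with $t-n_0$, where $t$ is the bad time following the run.

We treat the classes $i=0,\dots,q$ in turn. Put $j_0=0$, and $j_i=C_3^in_0/H$ for $i\ge1$, with $C_3$ a large integer. Given $j_i+1$ consecutive proper gaps, let $I^-$ be the block of class $i$ of the first one, shifted by $-n_0$. Let $I^+$ be that of the last one, shifted by $n_0$. Note that $|I^-|=|I^+|$, and ignore empty blocks. The family $\cw_i$ consists of the words on
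\[
[a,b]=[\min I^-+5\ell,\ \min I^+-5\ell]
\]
which exhibit such gaps and for which $[a+N,b-N]$ is good. Condition \eqref{e.sep} holds. Let $T_w$ say that the bad time preceding this run is in $I^-$, and let $S_w$ say that the bad time following it is in $I^+$. Put $p_w=\gamma_*|I^-|$. These events have at most $e^{C\ell}\le\zeta/r$ strips, which determines the constant in $m$.

Let $g_0=g$, and let $g_{i+1}$ come from $g_i$ and $\cw_i$ by Proposition~\ref{p.pair}. This is legitimate if $C_3$ is large. Write $\mu_i$ for the law of $g_i$ and $\beta_i$ for the corresponding $\beta$. Let $n_*\lesssim N$ be twice the maximal length of the words in these families. Take $N^+=Cn_*$ so that $g^+=g_{q+1}$ has complexity $N^+/C_0$.

\emph{Step 3. Comparison with $\mu$.} We prove by induction that $\beta_i\lesssim\Gamma^2/\ell$. Assume this for the classes below $i$. If $T_w$ and $S_w$ both hold for some $w\in\cw_j$, then the run is shorter than $n_*$ and both its classes are $j$. Also $p_w\lesssim\Gamma$. Proposition~\ref{p.pair}(4) therefore gives the following two facts.
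\begin{itemize}
\item[(a)] If $A\subset G_{[0,v]}$ lives on $[-N,v+N]$ and $v\ge n_*$, then $\mu_i(A)\le(1+\tilde O(\Gamma))\mu(A)+\tilde O(\Gamma^2)$.
\item[(b)] Let $A\subset T\cap G_{[1,v]}$ be simple and live on $[-N,v+2\ell]$. Suppose that $v\ge n_*$, or that $v>3n_0/2$ and the initial class is at least $i$ on $A$. Then, for $j\le i$,
\[
\mu_i(A)\le(1+\tilde O(\Gamma))\mu_j(A)+\tilde O(\Gamma^2/\ell).
\]
The time reversal also holds.
\end{itemize}
For (b), apply the proposition to the disjoint union of $\ell$ consecutive shifts of $A$. Any occurrence in the interval concerned is long enough to belong to the run.

By Proposition~\ref{p.pair}(2), the mass and \eqref{e.flux} are the same for $\mu_i$ and $\mu$. So $\mu_i(G_{[0,n]})\ge1-\tilde O(\Gamma)$, and (a) yields
\begin{equation}\label{e.close}
\big\|\one_{G_{[0,n]}}(\mu_i-\mu)\big\|\lesssim\Gamma\quad\text{for events living on }[-N,n+N].
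\end{equation}
Likewise, the event that a run of initial class at least $i$ follows the bad time $0$ has the same measure for $\mu_i$ and $\mu$. Group the possible ends of this run into intervals of length $\ell$. By (b) and \eqref{e.equi}, it ends before time $n$ with $\mu_i$-measure $\tilde O(\Gamma^2/\ell)$. So (b) gives closeness in norm on this event. Together with \eqref{e.close}, this shows that
\begin{equation}\label{e.equi2}
\text{\eqref{e.equi} holds for $\mu_i$ on the event that $n_0$ lies in no block of class less than $i$.}
\end{equation}
The time reversal holds too.

Next we bound the areas of slices. Let $h_J=d\mu_i/d\mu$ on the words and weak coordinates of an interval $J\subset[0,n]$. It is the ratio of the areas of the corresponding slices. Before division by $\mathsf m$, we have $\mu_i(h_J<\ell^{-5})\le\ell^{-5}$ and $\mu(h_J>\ell^5)\le\ell^{-5}$. By \eqref{e.close}, all the $h_J$ lie in $[\ell^{-5},\ell^5]$ outside a subset of $G_{[0,n]}$ of $\mu_i$-measure $\tilde O(\Gamma)$. There, by Lemma~\ref{l.dist}(3) for $g$, adding $j\ge\ell$ letters multiplies the area of a $g_i$-slice by at most $e^{-cj}$. If $q$ is large, the slices of $\cw_i$ are then regular, and their subslices with $\ell$ extra letters have relative area at most $P^{-2}$. Since $\ell$ consecutive shifts of the occurrences are disjoint, the exceptions among the occurrences starting at a given time have measure $\tilde O(\Gamma/\ell)$.

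As the $\Sigma_j$ take the thin subslices of the words $vw$, with $|v|=\ell$, which continue the run. The term $p_w\area\Sigma_\infty$ contributes $\tilde O(\Gamma^2/\ell)$ to $\beta_i$, by the last estimate and \eqref{e.flux}. For the other terms, split $T_w$ according to the bad time $t\in I^-$, and shift $t$ to $0$. The shifted cylinders of the words $vw$ are pairwise disjoint, live on $[\ell,n]$, and place $n_0$ in a block of class $i$. So \eqref{e.equi2} bounds these terms by $\tilde O(\Gamma^2/\ell)$. The same holds for $S_w$. Since $\zeta\le\Gamma^2$, the induction is complete.

\emph{Step 4. Long runs rarely end.} Let $\nu=\mu_{q+1}$. Consider the event that a run longer than $n_*$, of final class $i\le q$, is followed by the bad time $0$. If $0$ lies in the block $I^+$ of a served occurrence of $\cw_i$, then $S_w$ holds and $T_w$ fails. This part has $\mu_{i+1}$-measure at most $C\beta_i$. Otherwise the marking rule has failed or the slice is not served. Given a long good past, that event lives on $[-n_*,-\ell]$ and has $\mu_i$-measure $\tilde O(\Gamma)$. By the reversal of \eqref{e.equi2}, this second part has $\mu_i$-measure $\tilde O(\Gamma^2/\ell)$. The class $\infty$ is bounded in the same way. By (b), all these bounds pass to $\nu$. Starts and ends of runs longer than $n_*$ have the same frequency, so
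\begin{equation}\label{e.gain}
\nu\big(G_{[0,n_*]}\setminus G_{[-n,n]}\big)\lesssim\Gamma^2 .
\end{equation}

\emph{Step 5. The new stage.} Let $\hat G$ be the set of words on $[-N^+,N^+]$ for which $[-N^++N,N^+-N]$ is good. Then $\nu(\hat G_0)=1+\tilde O(\Gamma)$. Let $Z\subset\hat G$ be the set of states which are slow for $\nu$. By \eqref{e.memory}, no state is slow for $\mu$, even with $1/100$ in place of $1/50$. Hence $\mu(Z)\lesssim\Gamma$, by \eqref{e.close} and Markov's inequality. By \eqref{e.memory} again, the event that $\hat G_{[0,40N^+]}$ holds and the states at $20N^+$ and $40N^+$ are in $Z$ has $\mu$-measure $\tilde O(\Gamma^2)$. By (a), the same is true for $\nu$. In view of \eqref{e.gain}, Lemma~\ref{l.prune} applies to $\hat G$ with $\eta\lesssim\Gamma^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.baker}]
Let $\Gamma_j=(j+j_0)^{-2}$ with $j_0$ large. Start from Proposition~\ref{p.first}, with a much larger $A$ and a much smaller $\vare$, and iterate Proposition~\ref{p.step}. For small $\gamma$ we obtain stages $(g_j,G_j,N_j,\Gamma_j)$ with $N_j\ge3^jN_0\ge e^{j+j_0}$. Their masses are bounded below by some $\mathsf m_\infty>0$, because $\sum\Gamma_j|\log\Gamma_j|^C<\infty$.

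The perturbations have total $C^1$ size $O(\sum N_j^{-1/50})$, and the other sizes in Proposition~\ref{p.pair}(1) are exponentially small. So the maps stay admissible and converge in $C^1$ to a map $g$ with the required bounds. For each $n$ and all large $j$, the closed set of points whose $g_j$-orbit stays in the domain during $[-n,n]$ has measure at least $\mathsf m_\infty$. The same then holds for $g$. Letting $n\to\infty$, the horseshoe of $g$ has measure at least $\mathsf m_\infty$.
\end{proof}

\section{A fat horseshoe near any diffeomorphism}\label{s.any}

The \emph{defect} of an ergodic measure is the sum of its positive Lyapunov exponents minus its entropy. We shall derive Theorem~\ref{t.A} from the next result, in which $C$ depends only on $M$.

\begin{Theorem}\label{t.defect}
Let $f$ be a smooth conservative diffeomorphism. Let $\mu$ be an ergodic measure whose support has a dominated splitting $E^u\oplus E^s$ with angle at least $\alpha$, the exponents being positive on $E^u$ and negative on $E^s$. Suppose that its defect $\Delta$ is less than the absolute values of its largest and smallest exponents, and that $\Delta/\alpha$ is small. Then, for every $\vare>0$, there is $\varphi\in\Diff$ within $C\Delta/\alpha+\vare$ of the identity such that $f\circ\varphi$ has a fat horseshoe.
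\end{Theorem}

We use the following known results.
\begin{enumerate}
\item[(F1)] Smooth maps are dense in $\Diff$ \cite{Av}.
\item[(F2)] A generic $f\in\Diff$ either has only zero exponents almost everywhere, or is ergodic and has a dominated splitting $TM=E^u\oplus E^s$ separating positive from negative exponents, none being zero \cite{ACW1}.
\item[(F3)] For a generic $f\in\Diff$, the manifold is a homoclinic class \cite{BC}. If it has no dominated splitting, then $f$ is approximated by conservative maps $g$ with a periodic point $z=g^n(z)$ such that $Dg^n(z)=\id$ \cite{BDP}.
\item[(F4)] Let $f$ be smooth and conservative, let $\mu$ be ergodic and hyperbolic with positive entropy, and let $\delta>0$. Arbitrarily $C^1$ close to $f$ there is a smooth conservative map with an \emph{affine horseshoe}: in a volume-preserving chart of a neighborhood of it, the map is locally affine, with a constant diagonal linear part having distinct positive entries. The horseshoe is $\delta$-close to the support of $\mu$, its exponents are $\delta$-close to those of $\mu$, and its entropy exceeds $h_\mu(f)-\delta$. This is the conservative case of \cite[Theorem B$'$]{ACW2}.
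\end{enumerate}
We also use the fact that a divergence-free vector field near a convex set can be cut off, by cutting off its potential.

\begin{proof}[Proof of Theorem~\ref{t.A}]
It suffices to approximate a generic $f$. Suppose first that $f$ is in the second case of (F2). There is $\chi>0$ such that, for large $n$, both $\|Df^n|E^s\|$ and $\|Df^{-n}|E^u\|$ are less than $e^{-\chi n}$ on an open set of measure close to $1$. This persists for a smooth approximation of $f$. A positive measure set of ergodic components of Lebesgue measure is then hyperbolic, with splitting $E^u\oplus E^s$. Almost all of them have zero defect, by Pesin's formula \cite{Pe} and Ruelle's inequality. Theorem~\ref{t.defect} applies with $\Delta=0$.

In the other case there is no dominated splitting. By (F3), (F1) and a local linearization, we may replace $f$ by a smooth map having a periodic ball on which the return map is the identity. Take a baker map with $u=1$ and $j^{d-1}$ letters, which contracts each stable coordinate by $1/(j+1)$. For large $j$, the defect $(d-1)\log(1+1/j)$ of its measure of maximal entropy is less than $\log(j+1)$. This baker map extends to the time-one map $F$ of a compactly supported conservative isotopy of $\RR^d$: spread the boxes apart, deform and rearrange them, and bring them back.

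Compose $f$ with a rotation of angle $2\pi/n$ in a smaller ball. Then insert a rescaled copy of the isotopy, cut in $n$ pieces, in $n$ disjoint balls permuted by the rotation. The perturbation has size $O(1/n)$. The new map has a horseshoe with return map $F$. Its angle is bounded below independently of $n$, while its exponents and its defect are those of $F$ divided by a multiple of $n$. Theorem~\ref{t.defect} applies, and we let $n\to\infty$.
\end{proof}

We turn to Theorem~\ref{t.defect}. For an affine horseshoe, let $x$ and $y$ be the most expanded and the most contracted coordinates, and let $\xi=(x',y')$ be the others. A \emph{gridded return} is a box $Q$ parallel to the axes, together with first-return branches $a\in\ca$ of a common return time $n_0$, such that:
\begin{itemize}
\item the branches are disjoint, cross $Q$ as for a baker map, and have a common linear part;
\item the map is affine and diagonal near their orbits;
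\item their $x'$-projections are the cells of a regular grid, each cell being used by $n_1$ branches, and the $y'$-projections of their images are the cells of a regular grid, each being used $n_1'$ times.
\end{itemize}
Spreading the strong sides evenly gives a tiling. The domains fill a proportion $\kappa$ of $Q$, and $n_0^{-1}\log(1/\kappa)$ is the defect.

\begin{Lemma}\label{l.grid}
Take an affine horseshoe whose defect $\Delta$ is less than the absolute values of its two extreme exponents, and let $\delta>0$. An arbitrarily $C^1$ small smooth conservative perturbation has a gridded return, in the same chart, with exponents $\delta$-close to the original ones and defect at most $\Delta+\delta$. The numbers $n_i$ of its tiling are distinct, and so are the $n_i'$.
\end{Lemma}

\begin{proof}
Let $h$ be the entropy. By hypothesis, $h$ exceeds the sum of the weak unstable exponents, and also the absolute value of the sum of the weak stable ones. Take $\delta$ smaller than these margins. In this proof constants depend on the horseshoe and on $\delta$.

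Choose a proper subhorseshoe of entropy greater than $h-\delta/4$, and a point outside it which is homoclinic to one of its periodic points. Consider orbits which leave this point, travel in the subhorseshoe and come back. For all large multiples $n$ of the period, they give $e^{(h-\delta/3)n}$ first-return branches of time $n$ to a fixed small box $Q_1$ around the point. These branches are $e^{-Cn}$-separated. Choose $n$ so that the weak entries of their linear part are within $1+o(1)$ of powers of $2$. A diagonal correction of size $o(1)$ on $Q_1$ makes them exactly so. We may also translate each branch separately, in $x'$ and in $y'$, by at most $\eta=e^{-Cn}$.

Split most of the branches into $k=n^2$ disjoint sets $\ca_0,\dots,\ca_{k-1}$, whose cardinalities are powers of $2$ greater than $e^{(h-\delta/2)n}$. We consider words with $a_t\in\ca_t$. The $x'$-position of such a word is $\sum_tE^{-t}c(a_t)$, where $E=\operatorname{diag}(2^{e_i})$ and each $e_i$ is comparable to $n$. Each $c(a)$ may be changed by $\eta$. The $y'$-position of the image has the same form, with time reversed and with independent parameters.

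\emph{Switches.} On any interval of a suitable bounded length we can arrange two words to make the same contribution to both positions. Indeed, divide the interval into three parts. On the first part, ending at $t$, the pigeonhole principle gives two words whose $x'$-contributions differ by at most $\eta E^{-t}/3$, because $\#\ca_t\ge e^{cn}\det E$. On the third part choose two words in the same way for $y'$. On the middle part use fixed letters, enough of them to make the $x'$-contribution of the third part and the $y'$-contribution of the first part equally small. Translating one letter of the first part and one of the third cancels both differences. We can then prescribe any further $x'$-difference up to $\eta E^{-t}/3$, with no effect on $y'$, or vice versa. We call such a pair of words a switch.

Reserve the first and the last $t_0=O(n)$ times. They will hold switches, separated by a bounded number of fixed letters from the other times, which we call free.

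\emph{Digits.} Let $\sigma_i=2^{-(t_0+C')e_i}$, with $C'$ a large integer. Take the $ke_i$ binary places following $\sigma_i$ in the $i$-th coordinate. Divide them into consecutive groups, one for each free time, of lengths between $e_i$ and $e_i+C$. Translate each letter of a free time $t$ so that its contribution has no digits beyond the $t$-th groups, and so that its digits in these groups, for all coordinates together, are equidistributed over $\ca_t$. These translations are smaller than $\eta$. Reading the digits from the last group to the first, we see that the total contribution of the free letters, modulo $(\sigma_i)$, is exactly equidistributed on the grid of mesh $(2^{-ke_i}\sigma_i)$.

The integer parts, in units of $\sigma_i$, involve $O(n)$ binary digits, with a constant independent of $t_0$. Provide one switch at the beginning to cancel each digit. Do the same for $y'$ with switches at the end. Every choice of the free letters now extends to exactly one word for which all the integer parts are cancelled. These words form $\ca$, and $n_0=kn$.

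Their $x'$-positions equidistribute on a grid in a box $z+\prod[0,\sigma_i]$. Let the $x'$-side of $Q$ be $z'+\prod[0,\sigma_i]$, where $z'=z+E^{-k}z'$. Define the $y'$-side likewise, and keep the strong sides of $Q_1$. This is a gridded return. The returns are first returns because the $\ca_t$ are disjoint. All but $O(n)$ of the $n^2$ times are free, which gives the defect. Halving a few of the $\ca_t$ beforehand makes $n_1$ and $n_1'$ different from the weak grid numbers.
\end{proof}

The next lemma narrows the gaps. It uses products of Cantor sets with varying ratios, as in \cite{Bo}. Preserving volume forces the ratios to vary slowly, which is why this construction alone does not give positive measure.

\begin{Lemma}\label{l.narrow}
Let $f$ have a gridded return of defect $\Delta$, and let $\vare>0$. There are a narrowing family $B_\gamma$ converging to its tiling and smooth conservative maps $\varphi_\gamma$, within $C\Delta/\alpha+\vare$ of the identity, as follows. Here $C$ depends only on $M$, and $\Delta/\alpha$ is assumed small.
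\begin{enumerate}
\item Let $\alpha$ bound from below the angle between $E^u$ and $E^s$. Then $f\circ\varphi_\gamma$ has a horseshoe whose return map is the full shift on $\ca$. On it, the derivative of the return map is triangular, with the diagonal of $B_\gamma$ and with the other entries bounded independently of $\gamma$.
\item Suppose that the tiling is dominated, and let $\alpha$ bound from below the angle between each axis and the span of the others. Then $\varphi_\gamma$ can be chosen so that the return map is conjugate to $B_\gamma$, on the $e^{-A_0/\gamma}$-neighborhood of the horseshoe of $B_\gamma$, by a locally affine map. Its linear part is constant and diagonal, with entries between $e^{-A_0/\gamma}$ and $e^{A_0/\gamma}$, and with strong entries equal up to a factor $A_0$. The constant $A_0$ does not depend on $\gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Constants $C'$ may depend on the gridded return. Normalize $Q$ to be the unit cube. For $0<\tau\le1$, interpolate the strong sides linearly between those of the tiling ($\tau=0$) and the actual ones ($\tau=1$), keeping their order within each weak cell. They then fill a proportion $\kappa_\tau=1-\tau(1-\kappa)$.

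Fix a small $\tau_*$. Shrink the weak sides by the factor $1-\tau_*^3$, the $x$-sides by $(1-\tau_*^3)^{d-u-1}$ and the $y$-sides by $(1-\tau_*^3)^{u-1}$. We get baker maps $B^{(\tau)}$. The maps $B_\gamma=B^{(\tau_*)}$ form a narrowing family, with $\gamma$ comparable to $\tau_*$. After a perturbation of size $C'\tau_*^3$, the return map is $B^{(1)}$.

For a small $\eta$, choose $1=\tau_0>\dots>\tau_K=\tau_*$ with $1/\tau_{k+1}-1/\tau_k\le\eta$ and $K\le2/(\eta\tau_*)$. We build nested $x$-intervals, indexed by future words, using the subdivision of $B^{(\tau_k)}$ at the levels $j_{k-1}<j\le j_k$. We build $y$-intervals, indexed by past words, using it at the levels $i_{k-1}<i\le i_k$. Here $i_{-1}=j_{-1}=0$, and all later levels use $\tau_*$. Choose $j_0\ge K$. Choose the other indices, with increments between $2$ and $C'$, so that the intervals of levels $j_k$ and $i_k$ have comparable lengths.

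A word with $j_k$ future letters and $i_k-1$ past letters defines a rectangle of \emph{generation} $k$, lying over a box of weak coordinates. Let $F_k$ send it affinely onto the rectangle of the shifted word. Then $F_k$ has the linear part of $B^{(\tau_k)}$, and $F_0=B^{(1)}$. Inside a rectangle of generation $k$, and relative to its size, those of generation $k+1$ are $\tau_k/C'$-separated. The area-preserving maps $F_k^{-1}F_{k+1}$ move them by at most $C'\eta\tau_k^2$.

Join these maps to the identity by affine isotopies with linear parts $\operatorname{diag}(e^{\sigma s_k},e^{-\sigma s_k})$, $0\le\sigma\le1$, where $s_k=\log(\kappa_{\tau_k}/\kappa_{\tau_{k+1}})$. Cut off their Hamiltonians in the strong gaps, at a cost $C'\eta$ in the Hessian. Cut them off in the weak gaps too. This costs $o(1)$ if the rectangles are much smaller than the weak gaps. For a dominated tiling that holds with $j_0=K$. In general it holds when $j_0$ is large enough, since $x$ and $y$ are the extreme coordinates for $B^{(1)}$.

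Let $\Psi_\sigma$ be the composition of these isotopies, the finest being applied first. Then $B^{(1)}\Psi_1=F_K$ on the rectangles of generation $K$. Each isotopy is supported where the coarser ones are affine, so at each point at most one of them is not affine. Hence the vector field generating $\Psi_\sigma$ has derivative
\[
s\,(e_x\otimes dx-e_y\otimes dy)+O(C'\eta)+o(1),\qquad|s|\le\log(1/\kappa)=n_0\Delta .
\]
Cut $\Psi_\sigma$ into $n_0$ equal portions, and apply one at each step of the return, transported by $f$. This defines $\varphi_\gamma$. The main term commutes with $Df$. In case (2) its Riemannian norm is at most $Cn_0\Delta/\alpha$, which gives the size of $\varphi_\gamma$ if $\eta$ is small.

To get the conjugacy in (2), send each $B_\gamma$-cylinder of generation $K$ affinely onto the corresponding box. All the levels involved are at most $C'/(\eta\gamma)$. Composing with an iterate of $B_\gamma$ of at most this order makes the two strong entries comparable.

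In case (1) we control the angle only between $E^u$ and $E^s$. At each step, on each iterated box of generation $0$, conjugate the perturbation by a shear
\[
x'\mapsto x'+(x-x_0)v,\qquad y'\mapsto y'+(y-y_0)v',
\]
centered in that box. Choose $v,v'$ so that $e_x,e_y$ are replaced by the shortest vectors of $E^u,E^s$ with $dx=1$ and $dy=1$. The main term again has norm at most $Cn_0\Delta/\alpha$, and the derivative becomes triangular. The weak coordinates are now displaced by at most $C'$ times the size of the rectangles of generation $0$. For large $j_0$ this is much less than the weak gaps of generation $K$. So each itinerary is realized by an orbit with the same strong coordinates as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.defect}]
Apply (F4), Lemma~\ref{l.grid} and Lemma~\ref{l.narrow}(1). At a cost $C\Delta/\alpha+\vare/2$ we obtain horseshoes whose defect tends to zero with $\gamma$. Their exponents converge to distinct nonzero limits, and the off-diagonal entries are bounded. So they have dominated splittings into lines, with the angle between each line and the span of the others at least some $\alpha'>0$ independent of $\gamma$.

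Apply (F4) to their measures of maximal entropy. Dominated splittings persist, so the axes of the new affine horseshoes make angles at least $\alpha'/2$. Fix one whose defect is much smaller than $\vare\alpha'$, than its exponents and than the differences between them. Apply Lemma~\ref{l.grid} again. The resulting tiling is dominated, because $n_1$ and $n_1'$ are the two strong rates multiplied by $\kappa$. Lemma~\ref{l.narrow}(2) now gives, at a cost $\vare/4$, a return map conjugate to $B_\gamma$ by a map $\Pi$, for a narrowing family with dominated limit.

Apply Theorem~\ref{t.baker} with $A\gg A_0$ and a small $\vare'$. Near the horseshoe, $B_\gamma^\omega=B_\gamma\circ\tau$, where $\tau$ is a locally constant translation of size $O(e^{-A/\gamma})$. The strong entries of $\Pi$ are comparable, and the weak derivative of $\psi-\id$ is at most $e^{-A/\gamma}$. Hence $\Pi\psi\Pi^{-1}$, extended by the identity, is conservative and $(O(\vare')+o(1))$-close to the identity in $C^1$. The translation $\Pi\tau\Pi^{-1}$ can be cut off conservatively at a cost $o(1)$. We compose with these two maps on $Q$, at a cost less than $\vare/4$. The return map then has, as a horseshoe, the image under $\Pi$ of a fat horseshoe. Its orbit is a fat horseshoe for the diffeomorphism.
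\end{proof}

\end{document}
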